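\documentclass[10pt]{article}
\usepackage{a4,amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\adj}{\operatorname{adj}}

\title{Extremal incidences over general finite fields\\ and the linearity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a power of a prime $p$. We classify the sets of about $q$ points in the plane over $\F_q$ for which the trivial incidence bound is nearly attained. Apart from a small proportion of points, they come from vector spaces over subfields. Precisely, a set of at most $(1+\delta)q$ points that meets all but $\delta^2q^2$ lines differs from a linear blocking set in $O(\delta q)$ points, with an absolute implied constant. As a consequence, the linearity conjecture for small minimal blocking sets of $\PG(2,p^h)$ holds for every $h$ once $p$ exceeds an absolute constant.
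\end{abstract}

\section*{Preliminary notation}
Throughout, $q$ is a power of a prime $p$ and $F=\F_q$.
\begin{itemize}
\item The expressions $f\ll g$, $g\gg f$ and $f=O(g)$ mean $|f|\le\gamma g$ with $\gamma$ absolute. In particular $\gamma$ never depends on $p$ or $q$.
\item Points and lines of the projective plane $\PG(2,q)$ are both represented by non-zero vectors of $F^3$. The point $b$ lies on the line $\ell$ when $b\cdot\ell=0$.
\item $\xi=(\xi_1,\xi_2,\xi_3)$ is a vector of variables, and $\partial_i=\partial/\partial\xi_i$. Polynomials have coefficients in $F$. The entries of a vector or matrix of forms have a common degree.
\item An identity holds \textbf{on} $b^\perp$ if it holds for all $\xi$ over the algebraic closure with $b\cdot\xi=0$. We regard $b^\perp$ as a line of the dual plane.
\item $u\parallel v$ means that $u$ and $v$ are linearly dependent. A vector or matrix of polynomials is \textbf{primitive} if its entries have no non-constant common factor. Any polynomial vector parallel to a primitive $u$ is a polynomial multiple of $u$.
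\item If $t$ is a power of $p$, then $v^t$ and $W^{(t)}$ are the entrywise powers of a vector $v$ and a matrix $W$. For constant vectors we also use $v^{1/t}$.
\item A family of rational functions has \textbf{height} at most $D$ if it can be written over one denominator, with that denominator and all numerators of degree at most $D$.
\end{itemize}

\section{Introduction}

\subsection{Incidences}
Given a set $P$ of points and a set $L$ of lines, let $I(P,L)$ count the pairs $(b,\ell)\in P\times L$ with $b\in\ell$. Two points lie on only one line, so the Cauchy--Schwarz inequality gives the trivial bound
\begin{equation}\label{eq:trivial}
I(P,L)\le|P||L|^{1/2}+|L|.
\end{equation}
Over $\F_q$ this is attained, up to a constant, by subplanes defined over subfields. A basic problem is to decide which other configurations come close to it.

\subsection{Known bounds}
Bourgain, Katz and Tao \cite{BKT} obtained a power saving on \eqref{eq:trivial} over prime fields. It was made explicit by Helfgott and Rudnev \cite{HR} and improved by Stevens and de Zeeuw \cite{SZ}. Lewko \cite{Lewko} recently proved
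$$I(P,L)\ll(|P||L|)^{2/3}+|P|+|L|+|P||L|/p$$
in every field of characteristic $p$; see also Miao and Xie \cite{MX}. This is sharp over prime fields when $|P|=|L|$, but it says little when $p$ is small compared with $q$.

For general $q$, Jones \cite{Jones} gave an explicit saving for point sets whose projection has limited interaction with subfields, and Mohammadi \cite{Moh} gave further bounds of this kind. These conditions are sufficient only, and Jones asks for an algebraic condition on $P$ that is also necessary.

We address the extremal form of that question for sets of about $q$ points. At this size the main term of \eqref{eq:trivial} coincides with the error term in Vinh's bound $I(P,L)\le|P||L|/q+(q|P||L|)^{1/2}$ from \cite{Vinh}.

\subsection{Extremal sets over general finite fields}
A set of $q$ points that nearly attains \eqref{eq:trivial} must meet nearly every line, as we shall see. A set that meets every line is called a \textbf{blocking set}. It is \textbf{small} if it has fewer than $3(q+1)/2$ points, and \textbf{minimal} if no proper subset is a blocking set. Subfields supply many examples besides subplanes \cite{Lun,PP}.

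\begin{definition}[Linear blocking sets]
Let $\F_s$ be a subfield of $F$, and let $H\subseteq F^3$ be an $\F_s$-subspace with $|H|=sq$. The set $\Lambda$ of points represented by the non-zero vectors of $H$ is an \textbf{$\F_s$-linear blocking set}.
\end{definition}

Since $|H|\cdot q^2>q^3$, the set $\Lambda$ meets every line. It has at most $(sq-1)/(s-1)$ points, and a line through two of them contains at least $s+1$. The case $s=q$ gives a line, and $s=q^{1/2}$ gives Baer subplanes.

The \textbf{linearity conjecture}, stated by Sziklai \cite{Szik}, asserts that every small minimal blocking set of $\PG(2,q)$ is linear. It is known in the following cases:
\begin{itemize}
\item $q=p$, by Blokhuis \cite{Blok}, and $q=p^2$, by Sz\H{o}nyi \cite{Szonyi};
\item $q=p^3$ with $p\ge7$, by Polverino \cite{Pol}, with an extension to cubes of prime powers in \cite{PS};
\item sets having exactly $q$ points off some line, by Blokhuis, Ball, Brouwer, Storme and Sz\H{o}nyi \cite{BBBSS} and Ball \cite{Ball}.
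\end{itemize}
For general $q$, Sz\H{o}nyi \cite{Szonyi} proved that a small minimal blocking set meets every line in $1\pmod p$ points. Sziklai \cite{Szik} showed that most of its secants meet it in sublines. To our knowledge, the conjecture has not been proved for $q=p^h$ with any $h\ge4$, even for large $p$.

\subsection{Results}
Our main result holds in every finite field, and allows a positive proportion of the lines to be missed.

\begin{theorem}\label{thm:main}
Let $0<\delta\le1$. Let $P$ be a set of at most $(1+\delta)q$ points of $\PG(2,q)$ that meets all but at most $\delta^2q^2$ lines. Then there are a subfield $\F_s$ with $s\gg1/\delta$ and an $\F_s$-linear blocking set $\Lambda$ such that
$$|P\,\triangle\,\Lambda|\ll\delta q.$$
\end{theorem}

The closest earlier stability result is that of Sz\H{o}nyi and Weiner \cite{SW}. It shows that a set missing few lines is close to some blocking set, without identifying that set.

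We first deduce the inverse theorem for \eqref{eq:trivial}.

\begin{corollary}[Extremal incidences]\label{cor:inc}
Let $0<\delta\le1/3$, $|P|=q$ and $1\le|L|\le\delta^4q^2$. If
$I(P,L)\ge(1-\delta^2)|P||L|^{1/2}$,
then the conclusion of Theorem \ref{thm:main} holds for $P$.
\end{corollary}

\begin{proof}
Write $m(\ell)=|P\cap\ell|$ and $I=I(P,L)$. We have $I\le2\delta^2q^2$ by \eqref{eq:trivial}, and $\sum_{\ell\in L}m^2\ge(1-2\delta^2)q^2$ by Cauchy--Schwarz. The sum of $m(m-1)$ over all lines is $q(q-1)$, so its sum over the lines outside $L$ is at most $4\delta^2q^2$. Hence
$$\sum_\ell\max\{m-1,0\}\le I+2\delta^2q^2\le4\delta^2q^2.$$
As $\sum_\ell m=q(q+1)$, the number of lines missing $P$ exceeds this sum by exactly one. Apply Theorem \ref{thm:main} with $3\delta$.
\end{proof}

The condition is also sufficient. Let $\Lambda$ be an $\F_s$-linear blocking set with $q+k$ points, so that $k\le q/(s-1)$. Let $L$ consist of the lines that meet it at least twice. Every point of $\Lambda$ lies on a tangent, and hence by \cite{BB} on at most $k$ lines of $L$. Also $I(\Lambda,L)-|L|=k(q+1)-1$. Therefore $|L|\le k^2$, and any $q$ points of $\Lambda$ have at least $k(q-k)\ge(1-\frac1{s-1})q|L|^{1/2}$ incidences with $L$.

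For sets that meet every line, the error term disappears.

\begin{corollary}[Linearity]\label{cor:lin}
There are absolute constants $\delta_1>0$ and $p_0$ with the following properties.
\begin{enumerate}
\item For every $q$, each minimal blocking set of $\PG(2,q)$ with at most $(1+\delta_1)q$ points is linear.
\item If $p\ge p_0$, then for every $h\ge1$ each small minimal blocking set of $\PG(2,p^h)$ is linear.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $P$ be as in part 1. If $\delta_1$ is small enough, Theorem \ref{thm:main} provides $\Lambda$ with $s\ge3$ and $|P\setminus\Lambda|\le q/4$. Suppose that $b\in\Lambda\setminus P$. At most $(|\Lambda|-1)/s\le q/2$ lines through $b$ meet $\Lambda$ again. Each of the other lines through $b$ contains a point of $P\setminus\Lambda$, which is impossible. So $\Lambda\subseteq P$, and minimality gives $P=\Lambda$.

For part 2 write $|P|=q+k$ and $m(\ell)=|P\cap\ell|$. By Sz\H{o}nyi's theorem every $m(\ell)$ is $1\pmod p$. So
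$$|P|^2\ge\sum_\ell m(m-1)\ge p\sum_\ell(m-1)=p\,(k(q+1)-1)\ge pkq.$$
Thus $k\ll q/p$, and part 1 applies when $p$ is large.
\end{proof}

The same proof covers, in any characteristic, the small minimal blocking sets that meet every line in $1\pmod{p^e}$ points with $p^e\ge p_0$. The constants are effective, but we have not optimised them. We do not settle the conjecture for the finitely many primes below $p_0$. Consequences of the planar conjecture in higher dimensions are given by Van de Voorde \cite{VdV}.

\section{Structure for proving Theorem \ref{thm:main}}
If $\delta$ is bounded below, any line will serve as $\Lambda$. We therefore assume from now on that $\delta$ is smaller than a suitable absolute constant.

The proof has two components. The first attaches a polynomial vector to $P$ and finds a power of the Frobenius map in it. The second shows that this vector is multilinear in the Frobenius conjugates of $\xi$, and uses it to choose representatives of the points that are almost closed under addition.

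\subsection{The first component: From incidences to the Frobenius map}

\begin{definition}[Foliations]
A \textbf{$\delta$-foliation} is a set $B$ of $N$ points together with a primitive vector $\theta$ of forms of degree $k$, such that
\begin{enumerate}
\item $|N-q|\le4\delta q$ and $1\le k\le3\delta q$;
\item $\theta\cdot\xi=0$, and $\theta\parallel b$ on $b^\perp$ for every $b\in B$.
\end{enumerate}
\end{definition}

Geometrically, the lines $b^\perp$ are invariant for the $1$-form $\theta\cdot d\xi$. Since $k\ll\delta N$, a form of degree $O(k)$ that vanishes on every $b^\perp$ is zero. We use this repeatedly.

The next lemma is a version of the R\'edei polynomial construction used in \cite{Blok,Szonyi}.

\begin{lemma}\label{lem:redei}
If $P$ is as in Theorem \ref{thm:main}, there is a $\delta$-foliation $(B,\theta)$ with $B\subseteq P$.
\end{lemma}

\begin{proof}
Counting lines gives $|P|\ge(1-\delta^2)q$. By linear algebra, some non-zero form $E$ of degree at most $2\delta q$ vanishes at every line that misses $P$. Then $E\prod_{b\in P}(b\cdot\xi)$ vanishes at all $F$-points of the dual plane. The homogeneous ideal of those points is generated by the entries of $\xi^q\times\xi$, so
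$$E\prod_{b\in P}(b\cdot\xi)=\theta_0\cdot\xi^q,\qquad\theta_0\cdot\xi=0,$$
for a non-zero vector $\theta_0$ of forms of degree at most $3\delta q$.

For $b\in P$ and general $\xi\in b^\perp$, the vectors $\xi$ and $\xi^q$ span $b^\perp$. Hence $\theta_0\parallel b$ on $b^\perp$. Divide $\theta_0$ by the greatest common divisor of its entries, and discard the at most $3\delta q$ points $b$ for which $b\cdot\xi$ divides this divisor. The resulting vector is non-constant because it is orthogonal to $\xi$.
\end{proof}

\begin{proposition}\label{prop:frob}
Let $(B,\theta)$ be a $\delta$-foliation with $k>1$. Then there exist:
\begin{enumerate}
\item a power $s$ of $p$ with $s^2\le q$ and $sk=(1+O(\delta))q$; we put $Q=q/s^2$;
\item a primitive vector $A$ of forms with $\theta=\xi\times A^s$;
\item an invertible $3\times3$ matrix $W$ of homogeneous rational functions, of a common degree and of height $O(\delta Q)$, such that
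\begin{equation}\label{eq:two}
A=W\xi^Q\qquad\text{and}\qquad W^{(s)}A\parallel\xi.
\end{equation}
\end{enumerate}
\end{proposition}

We record some consequences. If $a=\deg A$, then $k=sa+1$, and so
\begin{equation}\label{eq:sizes}
1/s\ll\delta,\qquad a=(1+O(\delta))Q,\qquad Q\ll\delta k.
\end{equation}
The vector $C=\xi^{q/s}\times A$ has degree $O(k)$. On $b^\perp$ we have $b\cdot A^s=0$, since $\theta$ does not vanish identically there, and also $b\cdot\xi^q=0$. Taking $s$-th roots gives
\begin{equation}\label{eq:C}
b^{1/s}\cdot A=0\quad\text{and}\quad C\parallel b^{1/s}\qquad\text{on }b^\perp,\text{ for all }b\in B.
\end{equation}

\subsection{The second component: From the Frobenius map to a subspace}
The first relation in \eqref{eq:two} says that $A$ is linear in its highest Frobenius conjugate $\xi^Q$. The second says that, up to a scalar, it is linear in the lowest one. Playing them against each other gives linearity in all the conjugates between.

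\begin{proposition}\label{prop:multi}
In the setting of Proposition \ref{prop:frob}, we have $q=s^n$ for an integer $n\ge2$. There are a non-zero form $J$ and a vector $\widehat A$ of multilinear forms in $n-1$ vectors such that
$$JA=\widehat A(\xi,\xi^s,\dots,\xi^{s^{n-2}}).$$
\end{proposition}

\begin{proposition}\label{prop:linear}
In the same setting, some $\F_s$-linear blocking set contains all but $O(\delta q)$ points of $B$.
\end{proposition}

Proposition \ref{prop:multi} is what one would expect for a linear set, where $\theta$ is given by determinants whose rows are linear in the successive conjugates of $\xi$. The theorem of Esterov and Gusev \cite{EG} on systems with a single solution is a geometric analogue that guided the proof, although we do not use it.

\paragraph{Proving Theorem \ref{thm:main} from the propositions}
Take $(B,\theta)$ from Lemma \ref{lem:redei}. If $k=1$, then $\theta=\xi\times\ell$ for a constant vector $\ell$, and $B$ lies on the line $\ell$. Let $\Lambda$ be this line and let $s=q$, noting that $1=k\le3\delta q$. If $k>1$, take $\Lambda$ from Proposition \ref{prop:linear}.

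In both cases $s\gg1/\delta$, both $P$ and $\Lambda$ have at most $(1+O(\delta))q$ points, and they share at least $(1-O(\delta))q$ points. The theorem follows.

\subsection{The rest of this paper}
Section \ref{sec:lemmata} collects the lemmata. Sections \ref{sec:frob}, \ref{sec:multi} and \ref{sec:linear} prove Propositions \ref{prop:frob}, \ref{prop:multi} and \ref{prop:linear} respectively.

\section{Lemmata for proving the propositions}\label{sec:lemmata}

\subsection{Counting secants}
Fix a $\delta$-foliation and write $m=m(\ell)=|B\cap\ell|$. A \textbf{secant} is a line with $m\ge2$. Sums over $\ell$ will run over secants unless otherwise indicated.

At a secant, $\theta$ is parallel to two independent vectors, so it vanishes. Being primitive, $\theta$ does not vanish identically on any $b^\perp$. So each point of $B$ lies on at most $k$ secants. The following lemma shows that this is nearly attained on average. It is a form of the inequality of du Plessis and Wall \cite{dPW}, and we give a proof that is valid in every characteristic.

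\begin{lemma}\label{lem:secants}
We have $\sum(m-1)\ge k(N-k)$. Consequently $Nk-k^2\le\sum m\le Nk$, and there are at most $k^2$ secants.
\end{lemma}

\begin{proof}
Let $D$ be large. The vectors $\phi$ of forms of degree $D$ with $\phi\cdot\xi=0$ form a space of dimension $D(D+2)$. Let $\mathcal D$ be the subspace in which $\phi\parallel b$ on $b^\perp$ for all $b\in B$.

For $\phi\in\mathcal D$ we have $\theta\times\phi=\psi\xi$, where $\psi$ has degree $D+k-1$ and is divisible by $\prod_{b\in B}(b\cdot\xi)$. Moreover $\psi=0$ only if $\phi$ is a multiple of $\theta$. Hence
$$\dim\mathcal D\le\binom{D-k+2}2+\binom{D+k+1-N}2=D(D+2)-ND+\binom{k-1}2+\binom{N-k}2.$$

On the other hand, $\mathcal D$ is the kernel of the map that restricts $\phi\cdot d\xi$ to the $N$ lines $b^\perp$. The target of this map has dimension $ND$. In affine coordinates centred at a secant, write $\phi\cdot d\xi=f\,dx+g\,dy$. Its restriction to the line $t\mapsto(t\alpha,t\beta)$ is $(\alpha f+\beta g)\,dt$. The coefficient of $t^i$ here is a binary form of degree $i+1$ evaluated at $(\alpha,\beta)$. So these coefficients, for the $m$ lines through the secant, lie in a space of dimension at most $i+2$.

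The image therefore satisfies $\sum_{i\ge0}\max\{m-i-2,0\}=\binom{m-1}2$ linear conditions for each secant. For large $D$ all these conditions are independent, as finitely many Taylor coefficients can be prescribed freely in the target. Thus $\dim\mathcal D\ge D(D+2)-ND+\sum\binom{m-1}2$.

Comparing the two bounds and using $\sum\binom m2=\binom N2$, we obtain
$$\sum(m-1)\ge\binom N2-\binom{N-k}2-\binom{k-1}2=k(N-k)+k-1.$$
The other assertions follow from $\sum m\le Nk$.
\end{proof}

\begin{lemma}\label{lem:cheap}
Let $t$ be a power of $p$, and let $v$ be a non-zero vector of forms of degree at most $k/2$. Then $v\parallel b^t$ on $b^\perp$ for at most $N/2+2k$ points $b\in B$.
\end{lemma}

\begin{proof}
Let $B_1$ consist of these points, omitting the at most $k/2$ for which $v$ vanishes on $b^\perp$. Put $S=\sum\max\{|B_1\cap\ell|-1,0\}$. A line through two points of $B_1$ is a zero of $v$, so $S\le Nk/2$. Deleting a point of $B$ lowers such a sum by at most $k$, so $S\ge k(N-k)-k(N-|B_1|)$. Hence $|B_1|\le N/2+k$.
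\end{proof}

\subsection{Separating Frobenius conjugates}
Below, each $\eta_i$ denotes a block of three variables.

\begin{lemma}[Substitution]\label{lem:sub}
Let $t_0\le\dots\le t_r$ be powers of $p$. Let $\Phi(\eta_0,\dots,\eta_r)$ be a polynomial of degree less than $t_{i+1}/t_i$ in $\eta_i$ for each $i<r$.
\begin{enumerate}
\item If $\Phi(\xi^{t_0},\dots,\xi^{t_r})=0$, then $\Phi=0$.
\item If $\Phi(\xi^{t_0},\dots,\xi^{t_r})=0$ on $b^\perp$, then $\Phi$ vanishes on $(b^{t_0})^\perp\times\dots\times(b^{t_r})^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mixed-radix expansions are unique, so distinct monomials of $\Phi$ become distinct monomials in $\xi$. For part 2, take a basis $e_1,e_2$ of $b^\perp$ and argue in the same way with the bases $e_1^{t_i},e_2^{t_i}$.
\end{proof}

In particular, if $v\cdot\xi^t=0$ and $v$ has degree less than $t$, then $v=0$.

For a power $s>1$ of $p$, call a rational function \textbf{$s$-linear} if it has the form $\sum_i\xi_ih_i^s$ with $h_1,h_2,h_3$ rational. In that case $h_i^s$ is its $i$-th partial derivative. The next lemma is in the spirit of the arguments on lacunary polynomials in \cite{Redei,BBBSS}.

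\begin{lemma}[Separation]\label{lem:sep}
Let $1<s\le t$ be powers of $p$, and let $f_1,f_2,f_3$ have height at most $t/4$. If $f=\sum_lf_l\xi_l^t$ is $s$-linear, then so is each $f_l$.

Moreover, if a family of $s$-linear functions $\sum_i\xi_ih_i^s$ has height at most $D$, then the family of all their $h_i$ has height at most $2D/s$.
\end{lemma}

\begin{proof}
Suppose first that $\phi_1,\phi_2,\phi_3$ have height at most $t/2$, and that $\sum\phi_l\xi_l^t$ is an $s$-th power. Differentiating gives $\sum_l(\partial_i\phi_l)\xi_l^t=0$, and the numerators have degree less than $t$. So all $\partial_i\phi_l$ vanish, and each $\phi_l$ is a $p$-th power. Taking $p$-th roots divides $s$, $t$ and the height by $p$. By induction, each $\phi_l$ is an $s$-th power.

Apply this to $\phi_l=\partial_if_l$, which have height at most $t/2$. It shows that every $\partial_if_l$ is an $s$-th power. Also
$$\sum_l\Big(f_l-\sum_i\xi_i\partial_if_l\Big)\xi_l^t=f-\sum_i\xi_i\partial_if=0,$$
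with numerators of degree less than $t$. So $f_l=\sum_i\xi_i\partial_if_l$, which is $s$-linear.

For the last assertion, the derivatives $h_i^s$ have height at most $2D$. Their least common denominator is an $s$-th power.
\end{proof}

\begin{lemma}[Ramification]\label{lem:ram}
Let $s>2$ be a power of $p$, and let $G$ be a primitive vector, of any length, of forms of degree $g$. Suppose that $rG=\sum_i\xi_iH_i^s$ for a form $r$ and polynomial vectors $H_1,H_2,H_3$. Assume that the $H_i$ are not pairwise parallel, and that their entries together have no non-constant common factor. Then $\deg r\le2g/(s-2)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible factor of $r$. Differentiation gives $H_i^s\equiv(\partial_ir)G\pmod\Gamma$. So $\Gamma^2\nmid r$, since otherwise $\Gamma$ would divide every $H_i$. It also follows that $\Gamma$ divides every $H_l\wedge H_i$. Now
$$r^2\,G\wedge\partial_iG=(rG)\wedge\partial_i(rG)=\sum_l\xi_l(H_l\wedge H_i)^s.$$
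The right-hand side is divisible by $r^s$. It is non-zero for some $i$, by Lemma \ref{lem:sub}. So $r^{s-2}$ divides a non-zero form of degree at most $2g$.
\end{proof}

\subsection{A lemma about matrices}
This is an elementary fact about locally linearly dependent operators; compare \cite{BS}.

\begin{lemma}\label{lem:net}
Let $M_1,M_2,M_3$ be linearly independent $3\times3$ matrices over a field, and put $M(y)=\sum y_lM_l$. Suppose that $\det M(y)$ is not the zero polynomial, and that $\det(M_1^Tx,M_2^Tx,M_3^Tx)$ is the zero polynomial in $x$. Then the entries of the adjugate $\adj M(y)$ have a non-constant common factor.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. Fix $y^0$ with $M(y^0)$ invertible, and extend it to any basis $y^0,y^1,y^2$. Put $X_i=(M(y^0)^{-1}M(y^i))^T$. Then the identity matrix, $X_1$ and $X_2$ are independent, and $\det(x,X_1x,X_2x)=0$. The latter says that $x\times X_2x\parallel x\times X_1x$.

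Suppose that every eigenspace of $X_1$ is one-dimensional. Then $x\times X_1x$ has finitely many projective zeros, so it is primitive. Hence $x\times X_2x=c\,x\times X_1x$ for a constant $c$. This makes $X_2-cX_1$ scalar, a contradiction.

So $M(y^1-\lambda y^0)$ has rank at most one for some $\lambda$. Thus every projective line through $y^0$ contains a zero of $\adj M$, and this zero is not $y^0$. Ternary forms with infinitely many common projective zeros have a common factor.
\end{proof}

\subsection{A standard result from additive combinatorics}
The following goes back to Fournier \cite{Fou}.

\begin{lemma}\label{lem:group}
Let $\epsilon>0$ be sufficiently small. Let $U$ be a non-empty subset of a finite abelian group containing at least $(1-\epsilon)|U|^2$ solutions of $x+y=z$. Then there is a subgroup $H$ with $|H\,\triangle\,U|\ll\epsilon|U|$, which is preserved by every automorphism that preserves $U$.
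\end{lemma}

\begin{proof}
Let $r(x)=|U\cap(U+x)|/|U|$. Then $\sum_xr(x)=|U|$ and $\sum_{x\in U}r(x)\ge(1-\epsilon)|U|$, so $\sum_x|r(x)-1_U(x)|\le2\epsilon|U|$. Hence both $H=\{r\ge0.9\}$ and $H'=\{r\ge0.7\}$ differ from $U$ in $O(\epsilon|U|)$ elements.

The function $1-r$ is subadditive, so $z+H\subseteq H'$ for every $z\in H+H$. This gives $r(z)=1-O(\epsilon)$, and so $z\in H$. Thus $H$ is a subgroup, and its invariance is clear from its definition.
\end{proof}

\section{Proof of Proposition \ref{prop:frob}}\label{sec:frob}

\subsection{Finding $s$ and $A$}
Call a secant \textbf{radial} if $m\ge3$ and $\theta$ vanishes there to order exactly one. Counting the zeros of $\theta$ on the lines $b^\perp$ with multiplicity, Lemma \ref{lem:secants} shows that the secants of higher order contribute at most $k^2$ to $\sum m$. Those with $m=2$ contribute at most $2k^2$. So $\sum_{\rm radial}m\ge Nk-4k^2$. There are at most $k^2$ secants, so Cauchy--Schwarz gives
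\begin{equation}\label{eq:radial}
\sum_{\rm radial}m^2\ge(N-4k)^2.
\end{equation}

Choose a vector $w\in F^3$ that represents a line other than a secant. Let $\partial$ be differentiation in the direction $w$, and put $V=\theta\times\partial\theta$.

Consider a radial secant $\ell$, and write $\nu$ for the order of vanishing at $\ell$. Change coordinates so that $\ell=(0,0,1)$, and put $\xi=(x,y,1)$. The entry $\theta_3=\theta\cdot\ell$ vanishes on $m$ lines through $\ell$, so $\nu(\theta_3)\ge m\ge3$. Since $x\theta_1+y\theta_2+\theta_3=0$, the linear part of $(\theta_1,\theta_2)$ is $c(-y,x)$ with $c\ne0$. So $V_3$ has the non-zero linear part $c^2(w_2x-w_1y)$, while $V_1$ and $V_2$ have order at least $m$. In particular $V\ne0$, and
\begin{equation}\label{eq:contact}
\nu(V_1/V_3)\ge m-1,\qquad\nu(V_2/V_3)\ge m-1.
\end{equation}

The vector $V$ is not parallel to a constant vector, because $\theta\cdot V=\theta\cdot\xi=0$ would then force $k=1$. So we may write $V\parallel A^s$, with $A$ primitive of degree $a\ge1$ and with the power $s$ of $p$ as large as possible. Then $sa\le2k$. By maximality, the ratios of the entries of $A$ are not all $p$-th powers. Equivalently,
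\begin{equation}\label{eq:sepA}
A\times\partial_iA\ne0\quad\text{for some }i.
\end{equation}

Let $\Psi$ be a non-zero entry of this vector; it has degree at most $2a$. By \eqref{eq:contact}, after a constant linear transformation of the entries of $A$, two of them have order at least $(m-1)/s$ at a given radial secant. So $\Psi$ has order at least $(m-1)/s-1$ there.

If $\Psi$ does not vanish on $b^\perp$, the sum of these orders over the radial secants through $b$ is at most $2a\le4k/s$. The sum of $m$ over those secants is then at most $k(s+5)$. There are at most $4k$ other points $b$, and for each of them the sum of $m$ is at most $2N$. Summing over $b$ and using \eqref{eq:radial} gives
$$(N-4k)^2\le Nk(s+13).$$
Hence $sk\ge(1-O(\delta))q$, and in particular $s\gg1/\delta$.

The vector $\xi\times A^s$ is primitive. Otherwise $\xi\parallel A^s$ on some irreducible curve, where $A$ does not vanish identically. The coordinate ratios would then be $p$-th powers in the function field of that curve. They generate this field, which is not perfect, so that is impossible.

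Since $\theta$ is orthogonal to both $\xi$ and $A^s$, we may rescale $A$ so that $\theta=\xi\times A^s$. Then $k=sa+1$ and $s<q$. The vector $C=\xi^{q/s}\times A$ has degree $O(k)$, and \eqref{eq:C} holds by the argument given for it.

\subsection{Bounding $s$ from above}
Let $dA$ be the matrix with columns $\partial_iA$. By \eqref{eq:C}, the form $b^{1/s}\cdot A$ is divisible by $b\cdot\xi$. So its gradient $(dA)^Tb^{1/s}$ is parallel to $b$ on $b^\perp$. It follows that $((dA)^TC)\times\theta$ vanishes on every $b^\perp$. This vector has degree $O(k)$, so it is zero. Hence
\begin{equation}\label{eq:rho}
(dA)^T(\xi^{q/s}\times A)=\rho\,\theta
\end{equation}
for a form $\rho$.

The $i$-th entry on the left is $\xi^{q/s}\cdot(A\times\partial_iA)$, and $2a<q/s$. So $\rho\ne0$, by \eqref{eq:sepA} and Lemma \ref{lem:sub}. Comparing degrees gives $k\le q/s+2a$, and therefore
$$sk=(1+O(\delta))q,\qquad\deg\rho=q/s+2a-1-k\ll\delta q/s.$$
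Since $k>s$, we have $s^2<2q$. As both $s^2$ and $q$ are powers of $p$, this means $s^2\le q$. The estimates \eqref{eq:sizes} follow.

\subsection{Finding $W$}
Define a matrix $\Theta$ of rational functions by $\Theta\zeta=\rho^{-1}(dA)^T(\zeta\times A)$. It has height $O(\delta q/s)$ and satisfies
$$\Theta\xi^{q/s}=\theta,\qquad\Theta A=0,\qquad\xi^T\Theta=0.$$
The last identity follows from Euler's formula $(dA)\xi=aA$.

The entries of $\theta=\xi\times A^s$ are $s$-linear. By Lemma \ref{lem:sep} with $t=q/s$, so are the entries of $\Theta$. Thus each column of $\Theta$ has the form $S\xi$, where $S$ is a matrix of $s$-th powers with $\xi^TS\xi=0$. The quadratic monomials in $\xi$ are independent over the field of $s$-th powers, so $S$ is alternating. Therefore
$$\Theta\zeta=\xi\times W^{(s)}\zeta$$
for a matrix $W$ of homogeneous rational functions of a common degree. By the last part of Lemma \ref{lem:sep}, $W$ has height $O(\delta Q)$.

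Putting $\zeta=\xi^{q/s}$ gives $\xi\times(A-W\xi^Q)^s=0$. The entries of $\xi$ are independent over the $s$-th powers, so $A=W\xi^Q$. Putting $\zeta=A$ gives $W^{(s)}A\parallel\xi$.

Finally, suppose that $W$ is singular. By the same independence, $\xi$ is not in the image of $W^{(s)}$, and so $W^{(s)}A=0$. If $W$ has rank two, then $A$ is parallel to a vector of $s$-th powers, contrary to \eqref{eq:sepA}. If $W$ has rank one, then $A=W\xi^Q$ is parallel to a non-zero column of $W$. This forces $a\ll\delta Q$, contrary to \eqref{eq:sizes}. So $W$ is invertible, and the proposition is proved.

\section{Proof of Proposition \ref{prop:multi}}\label{sec:multi}

\subsection{Structure of the proof}
For a polynomial $\Phi(\eta_0,\dots,\eta_j)$, write
$$[\Phi]=\Phi(\xi,\xi^s,\dots,\xi^{s^j}).$$
By Lemma \ref{lem:sub}, $[\Phi]=0$ implies $\Phi=0$ whenever $\Phi$ has degree at most three in each of $\eta_0,\dots,\eta_{j-1}$.

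Say that a vector or matrix has \textbf{level} $j$ if it is primitive, homogeneous of degree one in each of $\eta_0,\dots,\eta_{j-1}$, and homogeneous in $\eta_j$. Its degree in $\eta_j$ is its \textbf{top degree}.

For $s^j\le Q$, put $Q_j=Q/s^j$ and consider the following statement.

\medskip\noindent
$(\mathrm H_j)$\quad There are a vector $A_j$ and a matrix $W_j$ of level $j$, with top degrees $g_j$ and $w_j$, such that $[A_j]\parallel A$, $[W_j]\parallel W$ and $w_j\le Q_j/20$.

\medskip\noindent
Proposition \ref{prop:frob} gives $(\mathrm H_0)$, with $A_0=A$ and with $W_0$ the primitive multiple of $W$. The inductive step rests on the following claim, whose proof is deferred.

\begin{claim}\label{claim}
Assume $(\mathrm H_j)$. Then the primitive part $R$ of $\adj W_j$ has degree at most one in each of $\eta_0,\dots,\eta_{j-1}$.
\end{claim}

\subsection{Proof of Proposition \ref{prop:multi}, assuming the claim}
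Assume $(\mathrm H_j)$. No implied constant below depends on $j$.

\paragraph{Relating $A_j$ and $W_j$}
By \eqref{eq:two} we have $[A_j\times W_j\eta_j^{Q_j}]=0$, and so $A_j\parallel W_j\eta_j^{Q_j}$. As $A_j$ is primitive, comparison of degrees gives
\begin{equation}\label{eq:d}
W_j\eta_j^{Q_j}=d(\eta_j)A_j
\end{equation}
for a non-zero form $d$. In particular $g_j\le Q_j+w_j$. Also $[A_j]$ is a non-zero multiple of $A$, so $s^jg_j+(s^j-1)/(s-1)\ge a$. By \eqref{eq:sizes}, these bounds give
\begin{equation}\label{eq:g}
(1-O(\delta))Q_j\le g_j\le\tfrac{21}{20}Q_j.
\end{equation}

\paragraph{Constructing $A_{j+1}$}
The matrix $\adj R$ is a non-zero polynomial multiple of $W_j$. So $R$ cannot have degree zero in any of $\eta_0,\dots,\eta_{j-1}$, and by the claim it has level $j$. Writing $g_{j+1}$ for its top degree, we also obtain
\begin{equation}\label{eq:w}
w_j\le2g_{j+1}.
\end{equation}

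Let $R^\sigma$ be obtained from $R$ by raising its coefficients to the power $s$, and define
$$A_{j+1}=R^\sigma(\eta_1,\dots,\eta_{j+1})\,\eta_0.$$
Since $[R]\parallel W^{-1}$, the second relation in \eqref{eq:two} shows that $[A_{j+1}]=[R]^{(s)}\xi$ is parallel to $A$.

The vector $A_{j+1}$ is primitive. Indeed, a common factor not involving $\eta_0$ would divide the entries of $R^\sigma$, and one involving $\eta_0$ would make $R$ have rank one. So $A_{j+1}$ has level $j+1$ and top degree $g_{j+1}$.

\paragraph{Controlling the degrees}
The argument for \eqref{eq:d} also gives
\begin{equation}\label{eq:r}
A_{j+1}(\eta_0,\dots,\eta_j,\eta_j^s)=r(\eta_j)A_j
\end{equation}
for a non-zero form $r$.

Regard $A_j$ as a polynomial in $\eta_0,\dots,\eta_{j-1}$, and let $G(\eta_j)$ be the list of all its coefficients. Then $G$ is primitive, and \eqref{eq:r} expresses $rG$ in the form required by Lemma \ref{lem:ram}. The conditions on the $H_i$ hold because $A_{j+1}$ is primitive. Specifically, if they were pairwise parallel, then $A_{j+1}$ would have a common factor linear in $\eta_j$.

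So $\deg r\le2g_j/(s-2)$. Since $1+sg_{j+1}=g_j+\deg r$, it follows that
\begin{equation}\label{eq:next}
g_{j+1}\le g_j/(s-2).
\end{equation}
Combining \eqref{eq:g}, \eqref{eq:w} and \eqref{eq:next} yields
\begin{equation}\label{eq:small}
\deg r\ll\delta Q_j,\qquad w_j\ll\delta Q_j,\qquad\deg d=Q_j+w_j-g_j\ll\delta Q_j.
\end{equation}
The bound on $w_j$ is now stronger than the one assumed in $(\mathrm H_j)$. This is why losses do not accumulate as $j$ grows.

\paragraph{Case 1: $Q_j\ge s$}
By \eqref{eq:d} and \eqref{eq:r},
$$(r/d)\,W_j\,\eta_j^{Q_j}=A_{j+1}(\eta_0,\dots,\eta_j,\eta_j^s).$$
Take coefficients with respect to $\eta_0,\dots,\eta_{j-1}$. Those on the right are $s$-linear functions of $\eta_j$. Those of $(r/d)W_j$ have height $O(\delta Q_j)$, by \eqref{eq:small}. So Lemma \ref{lem:sep}, with $t=Q_j$, shows that the coefficients of $(r/d)W_j$ are $s$-linear.

Clear denominators using the last part of that lemma. We find that $W_j$ is parallel to $W'(\eta_0,\dots,\eta_j,\eta_j^s)$, where the non-zero polynomial matrix $W'$ is linear in each of $\eta_0,\dots,\eta_j$ and homogeneous of degree $O(\delta Q_{j+1})$ in $\eta_{j+1}$.

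Let $W_{j+1}$ be the primitive part of $W'$. As in \eqref{eq:d}, the vector $W_{j+1}\eta_{j+1}^{Q_{j+1}}$ is a non-zero polynomial multiple of $A_{j+1}$. So $W_{j+1}$ still has degree one in each of $\eta_0,\dots,\eta_j$. Its top degree is $O(\delta Q_{j+1})$, which is at most $Q_{j+1}/20$. Thus $(\mathrm H_{j+1})$ holds.

\paragraph{Case 2: $Q_j<s$}
Here $Q_j\le s/2$, so \eqref{eq:g} and \eqref{eq:next} give $g_{j+1}=0$. Then $g_j+\deg r=1$, and \eqref{eq:g} forces $Q_j=1$. So $q=s^n$ with $n=j+2$, and $\widehat A=A_{j+1}$ is multilinear in $\eta_0,\dots,\eta_{n-2}$.

\medskip
Case 2 must eventually occur, so the proposition follows from the claim.

\subsection{Proof of Claim \ref{claim}}
Fix $i<j$. Write $W_j=\sum_l\eta_{i,l}M_l$, where $\eta_{i,l}$ are the variables of $\eta_i$ and the matrices $M_l$ do not involve them. We shall apply Lemma \ref{lem:net} over the field of rational functions in the other blocks. By Gauss's lemma, it gives a common factor of the entries of $\adj W_j$ that involves $\eta_i$. Since $\adj W_j$ is quadratic in $\eta_i$, this proves the claim.

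We have $\det W_j\ne0$ because $W$ is invertible. Two hypotheses remain to be checked. Note first that
$$\omega:=\deg[W_j]\le Q/20+Q/(s-1)\le Q/10.$$

By \eqref{eq:C}, we have $b^{1/s}\cdot[W_j]\xi^Q=0$ on $b^\perp$. Apply part 2 of Lemma \ref{lem:sub} to the polynomial $b^{1/s}\cdot W_j\zeta$, with exponents $1,s,\dots,s^j,Q$. Then substitute the powers of $\xi$ back into every block except $\eta_i$ and $\zeta$. For every $b\in B$, this gives
\begin{equation}\label{eq:tri}
\sum_ly_l\,b^{1/s}\cdot[M_l]\zeta=0\qquad\text{for }\xi\in b^\perp,\ y\in(b^{s^i})^\perp,\ \zeta\in(b^Q)^\perp.
\end{equation}

\subsubsection{The determinant vanishes}
Put $\Delta(x)=\det(M_1^Tx,M_2^Tx,M_3^Tx)$. A bilinear form in $3+3$ variables that vanishes on a product of two planes is singular. So \eqref{eq:tri} gives $[\Delta](b^{1/s})=0$ on $b^\perp$. By \eqref{eq:C}, the form $[\Delta](C)$ vanishes on every $b^\perp$. It has degree $O(k)$, and so it is zero.

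Since $[W_j]\xi^Q$ is a multiple of $A$, the polynomial
$$[\Delta]\big(\zeta'\times[W_j]\zeta\big)$$
vanishes when $\zeta=\xi^Q$ and $\zeta'=\xi^{sQ}$. Its degree in $\xi$ is at most $6\omega<Q$, and its degree in $\zeta$ is at most $3<s$. By Lemma \ref{lem:sub} it is the zero polynomial.

As $[W_j]$ is invertible, $[\Delta](x)$ is identically zero. Finally $\Delta=0$, because $\Delta$ has degree at most three in each of $\eta_0,\dots,\eta_{j-1}$.

\subsubsection{The matrices are independent}
Let $z$ be the vector with entries
$$z_l=C\cdot[M_l]\xi^Q=\xi^{sQ}\cdot\big(A\times[M_l]\xi^Q\big).$$
It has degree $O(k)$. By \eqref{eq:C} and \eqref{eq:tri}, we have $z\parallel b^{s^i}$ on $b^\perp$.

We check that $z\ne0$. The vector $A\times[M_l]\xi^Q$ has degree less than $sQ$. So $z=0$ would imply $A\parallel[M_l]\xi^Q$ for all $l$, and hence $A_j\parallel M_l\eta_j^{Q_j}$ for all $l$. One of the vectors $M_l\eta_j^{Q_j}$ is non-zero, by \eqref{eq:d}. It does not involve $\eta_i$, so it cannot be a polynomial multiple of $A_j$. This contradicts the primitivity of $A_j$.

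Now suppose that $M_1,M_2,M_3$ are dependent. Then there is a relation $\sum\kappa_lM_l=0$, where $\kappa\ne0$ is formed from minors of size at most two of the $3\times9$ matrix of their entries. We have $[\kappa]\ne0$, $\deg[\kappa]\le2\omega$ and $[\kappa]\cdot z=0$.

The vector $z$ vanishes identically on only $O(k)$ of the lines $b^\perp$. On each of the others, $[\kappa]\cdot b^{s^i}=0$, and so
$$v:=[\kappa]\times\xi^{s^i}\parallel b^{s^i}.$$
Moreover $v\ne0$, since $[\kappa]\parallel\xi^{s^i}$ would give $[W_j]=\sum_l\xi_l^{s^i}[M_l]=0$. But $\deg v\le2Q\le k/2$, which contradicts Lemma \ref{lem:cheap}. So the matrices are independent, and the claim is proved.

\section{Proof of Proposition \ref{prop:linear}}\label{sec:linear}
With $J$ as in Proposition \ref{prop:multi}, put
$$\widetilde\theta=J^s\theta=\xi\times(JA)^s,\qquad\widetilde C=JC=\xi^{s^{n-1}}\times JA.$$
Both vectors are multilinear in $\xi,\xi^s,\dots,\xi^{s^{n-1}}$. So they have the same degree,
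$$k_0=1+s+\dots+s^{n-1}=(1+O(\delta))k.$$
Both vanish at every secant, the second by \eqref{eq:C}. Also $\widetilde C(\xi)^s=\widetilde\theta(\xi)$ for every $\xi\in F^3$.

Let $\sigma(b)\le k$ be the number of secants through $b$. Let $B'$ be the set of $b\in B$ such that $\sigma(b)\ge k/2$ and $J$ does not vanish identically on $b^\perp$. Lemma \ref{lem:secants} gives $\sum_b(k-\sigma(b))\le k^2$, and $\deg J\le2Q$. So $|B\setminus B'|\ll k$.

\subsection{Choosing representatives}
Let $b\in B'$. The vector $\widetilde\theta$ is not identically zero on $b^\perp$, and $k_0\le q$. So it is non-zero at some $\xi_b\in b^\perp\cap F^3$. Put $u_b=\widetilde\theta(\xi_b)$, which is a vector of $F^3$ representing $b$. We shall show that there is a single binary form $\tau_b$ with
\begin{equation}\label{eq:tau}
\big(\widetilde\theta,\widetilde C\big)=\tau_b\,\big(u_b,u_b^{1/s}\big)\qquad\text{on }b^\perp.
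\end{equation}

Choose a basis of $b^\perp$ over $F$, with coordinates $t=(t_1,t_2)$. On $b^\perp$ we can write $\widetilde\theta=\tau u_b$ and $\widetilde C=\tau'u_b^{1/s}$, and both $\tau$ and $\tau'$ equal $1$ at $\xi_b$. They are obtained by evaluating multilinear forms $T$ and $T'$, in $n$ blocks of two variables, at $(t,t^s,\dots,t^{s^{n-1}})$.

Fix a block $i\in\{0,\dots,n-1\}$. Let $Z$ be the determinant of $T$ and $T'$, regarded as linear forms in that block. It is quadratic in each of the other blocks, and it vanishes at $(t,t^s,\dots,t^{s^{n-1}})$ whenever $t\in F^2$ corresponds to a secant.

For $t\in F^2$, put $t'=t^{s^{i+1}}$. Since $s^n=q$, the blocks $i+1,\dots,i+n-1$, read modulo $n$, take the values $t',t'^s,\dots,t'^{s^{n-2}}$. If $Z\ne0$, this substitution produces a non-zero binary form in $t'$, as in Lemma \ref{lem:sub}. Its degree is at most $4Q<k/2$, yet it has at least $\sigma(b)\ge k/2$ projective zeros. So $Z=0$.

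Hence $T/T'$ is independent of block $i$. This holds for every $i$, so $T/T'$ is constant. Evaluating at $\xi_b$ shows that the constant is $1$, which proves \eqref{eq:tau}.

\subsection{Counting additive triples}
For a secant $\ell$, let $B_\ell$ be the set of $b\in B'\cap\ell$ for which $\ell$ is a simple zero of $\tau_b$. At least $2\sigma(b)-k_0$ of the secants through $b$ are simple zeros of $\tau_b$. So Lemma \ref{lem:secants} gives
$$\sum_\ell|B_\ell|\ge(1-O(\delta))Nk=(1-O(\delta))sk^2.$$
There are at most $k^2$ secants. By convexity, there are at least $(1-O(\delta))s^3k^2$ ordered triples of distinct points that lie in a common $B_\ell$.

Take such a triple, with representatives $u_1,u_2,u_3$. The map $(\widetilde\theta,\widetilde C)$ vanishes at $\ell$. By Euler's formula its Jacobian matrix at $\ell$ annihilates $\ell$, and so has rank at most two. By \eqref{eq:tau}, the image of this matrix contains the three vectors $(u_i,u_i^{1/s})$. Hence there are $\alpha,\beta\in F$ with
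$$u_3=\alpha u_1+\beta u_2,\qquad u_3^{1/s}=\alpha u_1^{1/s}+\beta u_2^{1/s}.$$
They are non-zero because the points are distinct. Raising the second equation to the power $s$ and comparing it with the first gives $\alpha,\beta\in\F_s^*$.

Now let
$$U=\{\lambda u_b:\lambda\in\F_s^*,\ b\in B'\},\qquad|U|=(1+O(\delta))sq=(1+O(\delta))s^2k.$$
Each triple gives $s-1$ solutions $(\lambda\alpha u_1,\lambda\beta u_2,\lambda u_3)$ of $x+y=z$ in $U$, and different triples give different solutions. So there are at least $(1-O(\delta))s^4k^2=(1-O(\delta))|U|^2$ solutions.

Lemma \ref{lem:group} provides a subgroup $H\subseteq F^3$ with $|H\,\triangle\,U|\ll\delta sq$. It is invariant under $\F_s^*$, so it is an $\F_s$-subspace. Its cardinality is a power of $s$ and equals $(1+O(\delta))sq$, so $|H|=sq$.

Thus $H$ defines an $\F_s$-linear blocking set $\Lambda$. Each point of $B'\setminus\Lambda$ accounts for $s-1$ elements of $U\setminus H$, so there are $O(\delta q)$ such points. This proves Proposition \ref{prop:linear}, and with it Theorem \ref{thm:main}.

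\end{document}
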